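\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}

\title{On soliton resolution and sign changes for the NLKG\\ on the line when $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing power Nonlinear Klein--Gordon Equation on the line for every $p>1$, with no assumption on size or parity and with no Fermi Golden Rule. We show that a global solution of finite energy is asymptotic in $L^\infty$ to a sum of solitons if and only if its sign changes die out. We then switch off the force where $u<0$. This changes neither the soliton nor its linearization, with all its internal modes and threshold resonances. For the resulting equation we prove soliton resolution unconditionally: every finite energy solution blows up in finite time, or splits in the energy space into solitons and a free wave. The same holds for kink models, such as $\phi^4$, truncated beyond their vacua.
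\end{abstract}

\tableofcontents

\section{Introduction}

Our starting point is the Nonlinear Klein--Gordon Equation (NLKG)
\begin{equation}\label{nlkg}
u_{tt}-u_{xx}+u-|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R,\quad p>1,
\end{equation}
for real $u$, and its soliton
\[
Q(x)=\Big(\frac{p+1}{2}\Big)^{\frac1{p-1}}\operatorname{sech}^{\frac{2}{p-1}}\Big(\frac{p-1}{2}x\Big).
\]
The soliton is unstable, and the even solutions that stay close to it form a center hypersurface. Convergence to $Q$ on this hypersurface was proved by Krieger et al.\ \cite{KNS} for $p>5$, by Kowalczyk et al.\ \cite{KMM22} for $p>3$, by Li and L\"uhrmann \cite{LL} for the nonlinearity $u^2$, and by Cuccagna et al.\ \cite{CMMS} for $2\ge p>5/3$ under a Fermi Golden Rule. For $p=3$ there are results on long finite time intervals \cite{LS,PP}. For kinks we refer to \cite{KMM17,KMMV,CLY}. All these works are perturbative and depend on the spectrum of the linearization.

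Behind them lies the soliton resolution conjecture, which says that every global solution splits into solitons and radiation. It is a theorem for the damped NLKG on the line \cite{CMY}, and for some energy critical wave equations under symmetry \cite{DKM,JL}. For generic weighted data it holds for the sine-Gordon equation, once breathers are included \cite{CLL}. For \eqref{nlkg} even the nonexistence of small breathers is a delicate question, see \cite{KM}.

\subsection{On the linearization around $Q$ and the one-sided equations}

The operator $L_0=-\partial_x^2+1-pQ^{p-1}$ has the eigenvalues $1-k_j^2$, where $j\ge0$ and $k_j=1-(j-1)\frac{p-1}2>0$. It has a threshold resonance when some $k_j$ vanishes, see \cite{CGNT}. The number of eigenvalues tends to infinity as $p\to1^+$. For $j\ge2$ the eigenfunctions behave like $e^{-k_j|x|}$ and so decay more slowly than $Q$. An excited internal mode therefore drives the tail of $u$ through $0$, where the nonlinearity is singular. This region is what limits the range of $p$ in \cite{CMMS}. We will show that nothing else can obstruct convergence to solitons.

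We work with
\begin{equation}\label{eq}
u_{tt}-u_{xx}+W'(u)=0
\end{equation}
for three kinds of potentials. Each comes with a set $\cV$ of vacua and a set $\cS$ of solitons. We write $s_\pm=\max(\pm s,0)$.
\begin{itemize}
\item[(F)] \emph{The full NLKG.} $W(s)=\frac12s^2-\frac1{p+1}|s|^{p+1}$, $\ \cV=\{0\}$, $\ \cS=\{Q,-Q\}$.
\item[(P)] \emph{The one-sided NLKG}, that is, $u_{tt}-u_{xx}+u_+-u_+^p=0$. Here $W(s)=\frac12s_+^2-\frac1{p+1}s_+^{p+1}$, $\ \cV=(-\infty,0]$, $\ \cS=\{Q\}$.
\item[(K)] \emph{Truncated kink models.} $W=0$ on $\cV=\R\setminus(0,b)$, $W>0$ on $(0,b)$ and $W\in C^3([0,b])$. At $0^+$ and $b^-$ we have $W'=0$ and $W''>0$. The set $\cS$ consists of a kink $H$, with $H'=\sqrt{2W(H)}>0$, and of $H(-\,\cdot)$.
\end{itemize}
Equation (P) agrees with \eqref{nlkg} where $u\ge0$, so its linearization at $Q$ is again given by $L_0$. Up to a shift of $u$, class (K) contains $W=\frac14(1-u^2)_+^2$. Its kink is the $\phi^4$ kink, with the same internal mode and the same resonance. One-sided restoring forces are familiar from models of suspension bridges \cite{LM}.

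Set $d(s)=\operatorname{dist}(s,\cV)$, $\partial u=(u_t,u_x)$ and
\[
e=\tfrac12|\partial u|^2+W(u),\qquad e_+=|\partial u|^2+d(u)^2 .
\]
A \emph{finite energy solution} is a continuous solution such that $\partial u$ and $d(u)$ are continuous in $t$ with values in $L^2(\R)$. The usual contraction argument gives a unique maximal solution, which continues as long as $\int e_+\,dx$ stays bounded. The energy $E=\int e\,dx$ is conserved. In case (K) all solutions are global.

\subsection{Main results}

A \emph{configuration} consists of $N\ge0$ solitons $H_j\in\cS$, velocities $-1<v_1\le\dots\le v_N<1$, and functions $y_j$ such that
\[
y_j(t)/t\to v_j,\qquad y_{j+1}(t)-y_j(t)\to+\infty\qquad\text{as }t\to+\infty .
\]
With $\gamma_j=(1-v_j^2)^{-1/2}$ we put
\[
h_j(t,x)=H_j\big(\gamma_j(x-y_j(t))\big),\qquad \partial h_j:=(-v_j,1)\,\partial_xh_j .
\]
Points of spacetime are denoted by $z=(t,x)$.

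\begin{theorem}\label{thm1}
Let $p>1$ and let $u$ be a finite energy solution of \eqref{nlkg} defined for all $t\ge0$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] There is a configuration such that $\|u(t)-\sum_jh_j(t)\|_{L^\infty(\R)}\to0$ as $t\to+\infty$.
\item[\rm(b)] For every $R>0$ we have $u_+(z)\,u_-(z')\to0$ as $t\to+\infty$, uniformly in $x$ and in $|z'-z|\le R$.
\end{itemize}
In particular, {\rm(a)} holds with all $H_j=Q$ if and only if $\|u_-(t)\|_{L^\infty}\to0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $p>1$ and let $u$ be an even finite energy solution of \eqref{nlkg} defined for all $t\ge0$. If $\liminf_{t\to+\infty}u(t,x)\ge0$ for all large $x$, then $u(t)$ converges locally uniformly to $0$ or to $Q$.
\end{corollary}

So for every $p>1$, including $p=3$, a solution on the center hypersurface converges locally uniformly to $Q$ if and only if its tail is asymptotically nonnegative. For the one-sided equations no condition is needed, and the conclusion is stronger.

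\begin{theorem}\label{thm2}
Let $W$ be of type {\rm(P)}, with any $p>1$, or of type {\rm(K)}. Let $u$ be a finite energy solution of \eqref{eq} defined for all $t\ge0$. Then there are a configuration and a solution $u_L$ of $\partial_t^2u_L=\partial_x^2u_L$, with $\partial u_L(t)\in L^2$, such that, as $t\to+\infty$,
\begin{equation}\label{res}
\Big\|\partial u-\partial u_L-\sum_j\partial h_j\Big\|_{L^2(\R)}+\Big\|d(u)-\sum_jd(h_j)\Big\|_{L^2\cap L^\infty(\R)}\to0 .
\end{equation}
Moreover $u-h_j\to0$ uniformly on $\{|x-y_j(t)|\le R\}$, for every $j$ and $R$.
\end{theorem}

\begin{remark}
Let $M=\int H'^2dx$, which is the same for all $H\in\cS$. Then \eqref{res} gives $E=M\sum_j\gamma_j+\frac12\|\partial u_L\|_{L^2}^2$. We note three consequences.
\begin{itemize}
\item In case (P), if $\sup_t\inf_y\|u_+(t)-Q(\cdot-y)\|_{L^\infty}<Q(0)/2$, then $N=1$. This is conditional asymptotic stability, with scattering, for all $p>1$ and without parity.
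\item In case (K), a solution which joins the two components of $\cV$ has $N$ odd. If $E<3M$, it scatters to a single kink or antikink.
\item A nonnegative global solution of \eqref{nlkg} solves (P). It tends to $0$ uniformly near the light cone, which forces $\partial u_L=0$. Hence it converges in $H^1\times L^2$ to a sum of solitons.
\end{itemize}
\end{remark}

\begin{remark}
We do not prove that (b) always holds. In particular, we do not obtain unconditional asymptotic stability for \eqref{nlkg} itself, for $p=3$ or for $p$ close to $1$. The truncation in Theorem \ref{thm2} is a real change of the equation. For instance, the theorem applies to the truncated sine-Gordon potential, whereas the full sine-Gordon equation has wobbling kinks \cite{Se}.
\end{remark}

The proof has two parts. First, we show that a potential $\Psi$ of the energy--momentum tensor is convex up to a sublinear error. It follows that the limits of $u$ at large times do not radiate. Second, a solution which does not radiate, and whose tail has one sign, is a soliton. For the one-sided equations the sign comes for free, because $W'$ has one sign near each component of $\cV$.

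The reduction to a rigidity theorem follows the strategy of Martel and Merle \cite{MM} and of \cite{DKM}. Identity \eqref{vir} below is the local form of the virial identity of \cite{KMM17,KMM22}. The large scale use of the energy--momentum tensor, and the weight in Section \ref{sec:rad}, are close to the work of Lindblad and Tao \cite{LT} and of Wei and Yang \cite{WY} on the defocusing wave equation. Testing convexity by touching from above comes from the theory of viscosity solutions \cite{ALL}. Proposition \ref{p:bound} is Cazenave's argument \cite{Ca}. The representation of positive tails by exponentials is in the spirit of the Choquet--Deny theorem.

\section{Main estimates and proof of Theorems \ref{thm1} and \ref{thm2}}

From now on $u$ is a finite energy solution for $t\ge0$, in any of the three cases, and constants may depend on $u$. We write $\Box=\partial_t^2-\partial_x^2$. We set $\sigma=\min(1,p-1)$ in cases (F) and (P), and $\sigma=1$ in case (K). We fix $\epsilon_0>0$ so small that $W(s)\simeq d(s)^2$ and $W'(s)\ne0$ whenever $0<d(s)\le2\epsilon_0$.

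The conservation laws read $\partial_te=\partial_x(u_tu_x)$ and $\partial_t(u_tu_x)=\partial_x(e-2W(u))$. So there is $\Psi\in C^1$, the Airy stress function, with $\Psi(0,0)=0$ and
\[
\Psi_x=-\int_x^\infty e,\qquad \Psi_t=-\int_x^\infty u_tu_x,\qquad
\Psi_{xx}=e,\quad\Psi_{tx}=u_tu_x,\quad\Psi_{tt}=e-2W(u).
\]
For $|v|\le1$ let $X=\partial_t+v\partial_x$ and $Y=v\partial_t+\partial_x$. We also write $X$ for the vector $(1,v)$. We have
\[
X^2\Psi=\tfrac12(Xu)^2+\tfrac12(Yu)^2-(1-v^2)W(u).
\]
If $G$ is $C^1$ and piecewise $C^2$, then $\Box G(u)=G''(u)(u_t^2-u_x^2)-G'(u)W'(u)$. Therefore
\begin{equation}\label{vir}
X^2\Psi-(1-v^2)\Box G(u)=(\tfrac12-G'')(Xu)^2+(\tfrac12+G'')(Yu)^2+(1-v^2)(G'W'-W).
\end{equation}

\begin{proposition}[Boundedness]\label{p:bound}
We have $\sup_{t\ge0}\int e_+\,dx<\infty$.
\end{proposition}

Consequently $d(u)$ is bounded, $u$ is uniformly $\frac12$-H\"older in $(t,x)$, and $\Psi$ is Lipschitz.

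\begin{proposition}[Almost convexity]\label{p:conv}
Let $\alpha=6/(6+\sigma)<1$. For all $z$ with $t\ge0$, and all $|v|\le1$, $L\ge1$ and $0\le s\le L$,
\begin{equation}\label{ac}
\Psi(z+sX)\le\Big(1-\frac sL\Big)\Psi(z)+\frac sL\Psi(z+LX)+CL^\alpha .
\end{equation}
\end{proposition}

A \emph{profile of velocity} $v\in[-1,1]$ is a locally uniform limit $\bar u$ of $u(z_n+\cdot)$, where $t_n\to\infty$ and $x_n/t_n\to v$. It is a finite energy solution on $\R^2$, with the same bound on $\int e_+\,dx$. By the equation, $\partial u(t_n,x_n+\cdot)\rightharpoonup\partial\bar u(0,\cdot)$ weakly in $L^2$.

\begin{proposition}[Profiles do not radiate]\label{p:prof}
The limit $\psi(v)=\lim_{t\to\infty}\Psi(t,vt)/t$ exists for all $|v|\le1$. A profile of velocity $\pm1$ has $d(\bar u)\equiv0$. A profile of velocity $|v|<1$ satisfies
\begin{equation}\label{N}
\lim_{|t|\to\infty}\int_{x\ge vt+\delta|t|}e_+[\bar u]\,dx=0\qquad\text{for all }\delta>0 .
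\end{equation}
\end{proposition}

\begin{proposition}[Rigidity]\label{p:rig}
Let $\bar u$ be a finite energy solution on $\R^2$ with $\sup_t\int e_+\,dx<\infty$, which satisfies \eqref{N} for some $|v|<1$. In case {\rm(F)} assume also that $\bar u$ does not change sign in some half-plane $\{x\ge vt+R\}$. Then $\bar u$ is a constant in $\cV$, or $\bar u=H(\gamma(x-x_0-vt))$ with $H\in\cS$, $x_0\in\R$ and $\gamma=(1-v^2)^{-1/2}$.
\end{proposition}

These propositions yield the solitons. Given a configuration, we set
\[
\mathbf r=\partial u-\sum_j\partial h_j,\qquad \omega=\Big|W(u)-\sum_jW(h_j)\Big| .
\]

\begin{lemma}\label{l:dec}
Assume {\rm(P)}, or {\rm(K)}, or {\rm(F)} together with condition {\rm(b)}. Then there is a configuration such that, as $t\to\infty$:
\begin{itemize}
\item[\rm(i)] $\|d(u)-\sum_jd(h_j)\|_{L^\infty}\to0$;
\item[\rm(ii)] after translation by $y_j(t)$, $u-h_j\to0$ locally uniformly and $\mathbf r\rightharpoonup0$ in $L^2$;
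\item[\rm(iii)] for all $0\le\phi\in C_c^\infty(-1,1)$,
\begin{equation}\label{E}
\int\phi\Big(\frac xt\Big)\Big(\frac12|\mathbf r|^2+\omega\Big)dx\ \to\ \int\phi''\psi\,dy-M\sum_j\gamma_j\phi(v_j).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1 (Sequences of times).} Let $t_n\to\infty$ and suppose that $d(u(t_n,x_n))\ge\eta>0$. By Lemma \ref{l:small} below, $|x_n|\le t_n+C$. So a subsequence of $u(z_n+\cdot)$ converges to a profile with $d(\bar u(0))>0$. In case (F) this profile does not change sign, by (b). By Propositions \ref{p:prof} and \ref{p:rig} it is a soliton of velocity $v=\lim x_n/t_n\in(-1,1)$.

We repeat this with points whose distance from the earlier ones tends to infinity. Each soliton contributes at least $M$ to $\int u_x^2\,dx$, so the process stops after a bounded number of steps. This gives (i) and (ii) along a subsequence, with data which may depend on it.

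\emph{Step 2 (The energy).} By the weak convergence in (ii), the cross terms in $\int\phi\,|\partial u|^2dx$ vanish in the limit. The negative part of $W(u)-\sum_jW(h_j)$ tends to $0$ in $L^1$. Indeed, the function tends to $0$ uniformly near the centers, while far from them $W(u)\ge0$ and the $W(h_j)$ have small integrals. The energy of $h_j$ is $\gamma_jM$. Finally,
\[
\int\phi(x/t)\,e\,dx=\int\phi''(y)\,\frac{\Psi(t,ty)}t\,dy\to\int\phi''\psi\,dy .
\]
This proves \eqref{E} along the subsequence. It also shows that $\psi''$ is a finite measure on $(-1,1)$, with $\psi''\ge M\sum_j\delta_{v_j}$. So the $v_j$ lie in a finite set which does not depend on the sequence.

\emph{Step 3 (All times).} Only finitely many lists $\mathbf w=(H_j,v_j)_{j\le N}$ can occur. For each of them let $\Delta_{\mathbf w}(t)$ be the infimum over $y_1<\dots<y_N$ of
\[
\Big\|d(u)-\sum_jd(h_j)\Big\|_{L^\infty}+\sum_j\Big(\|u-h_j\|_{L^\infty(y_j-1,y_j+1)}+\Big|\frac{y_j}t-v_j\Big|\Big)+\sum_{j<N}\frac1{y_{j+1}-y_j}.
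\]
This is a continuous function of $t\ge1$. By Step 1, $\min_{\mathbf w}\Delta_{\mathbf w}(t)\to0$. If $\Delta_{\mathbf w}(t_n)\to0$, then $\mathbf w$ is the ordered list of solitons along $t_n$. So two different $\Delta_{\mathbf w}$ cannot tend to $0$ along the same sequence. By continuity, a single $\mathbf w$ has $\Delta_{\mathbf w}(t)\to0$.

We choose the $y_j(t)$ as approximate minimizers. Any profile at $(t_n,y_j(t_n))$ is a soliton of velocity $v_j$. At time $0$ it agrees with $H_j(\gamma_j\,\cdot)$ on $(-1,1)$, hence everywhere. Steps 1 and 2 now give (i)--(iii) as $t\to\infty$.
\end{proof}

\begin{proposition}[The remainder]\label{p:rad}
In cases {\rm(P)} and {\rm(K)} there is a free wave $u_L$ such that $\|\mathbf r-\partial u_L\|_{L^2}+\|\omega\|_{L^1}\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemma \ref{l:dec} shows that (b) implies (a). Assume (a) and suppose that (b) fails. Then some limit $\bar u$ of $u(z_n+\cdot)$, with $t_n\to\infty$, takes both signs. By (a), each $\bar u(t,\cdot)$ is $0$, or a positive soliton, or a negative soliton. These three families are at distance at least $Q(0)$ from each other in $L^\infty$, and $t\mapsto\bar u(t,\cdot)$ is continuous in $L^\infty$. This is a contradiction. The last claim of the theorem follows at once.
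\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Any limit of $u(t_n+\cdot,\cdot)$ is an even profile of velocity $0$, and it is nonnegative for large $x$. By Propositions \ref{p:prof} and \ref{p:rig} it equals $0$ or $Q$. The set of limit points of $u(t)$ is connected, so it is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We combine Lemma \ref{l:dec} and Proposition \ref{p:rad}. Far from the centers we have $d(u)^2\lesssim W(u)\le\omega+\sum_j|W(h_j)|$, which gives the $L^2$ convergence of $d(u)-\sum_jd(h_j)$.
\end{proof}

\section{Proof of Proposition \ref{p:bound}: bounds for global solutions}

In case (K) we have $e\ge ce_+$, and there is nothing to prove. In cases (F) and (P) write $d=d(u)$. Then $W(u)=\frac12d^2-\frac1{p+1}d^{p+1}$ and
\[
\tfrac12\Box d^2=1_{\{d>0\}}(u_t^2-u_x^2)-d^2+d^{p+1}.
\]
Hence
\begin{equation}\label{coer}
(p+1)\,e+\tfrac12\Box d^2\ge2\cdot1_{\{d>0\}}u_t^2+\tfrac{p-1}2\,e_+ .
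\end{equation}
For $y(t)=\int d^2dx$ this gives
\begin{equation}\label{y}
\tfrac12y''\ge2\int_{\{d>0\}}u_t^2\,dx+\tfrac{p-1}2\int e_+\,dx-(p+1)E .
\end{equation}
Let $y_*=2(p+1)E/(p-1)$. Since $y'^2\le4y\int_{\{d>0\}}u_t^2\,dx$, we have $yy''\ge\frac{p+3}4y'^2$ wherever $y\ge y_*$. Suppose that $y>y_*$ and $y'>0$ at some time. Then both inequalities persist, and $y^{-(p-1)/4}$ is positive, decreasing and concave on a half-line. This is impossible, so $y$ is bounded.

Since $y''\ge-C$, also $y'$ is bounded for $t\ge1$. From \eqref{y} and the conservation of energy we get
\[
\int_{t-1}^t\int(e_++d^{p+1})\,dx\,ds\le C,\qquad t\ge2 .
\]
Choose $s\in[t-1,t]$ with $\int e_+(s)\,dx\le C$. D'Alembert's formula from time $s$, with $|W'(u)|\le2+2d^{p+1}$, gives $d(u(t,x))\le C$. Finally,
\[
\tfrac12\int e_+\,dx=E+\tfrac1{p+1}\int d^{p+1}dx\le E+Cy .\qquad\square
\]

We will often use that small energy stays small. The next lemma applies to $u$ and to its profiles.

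\begin{lemma}\label{l:small}
There is $\epsilon_1>0$ with the following property. Let $J$ be an interval or a half-line with $\int_Je_+(s,x)\,dx\le\eta\le\epsilon_1$, and let $J_\tau=\{x:[x-\tau,x+\tau]\subset J\}$. As long as $|J_\tau|\ge1$,
\[
\sup_{J_\tau}d(u(s\pm\tau,\cdot))^2+\int_{J_\tau}e_+(s\pm\tau,x)\,dx\le C\eta .
\]
\end{lemma}

\begin{proof}
On intervals of length at least $1$ we have $\sup d(u)^2\le C\int e_+\,dx$. As long as $d(u)\le\epsilon_0$ in the region swept by $J_\tau$, we have there $W(u)\ge0$ and $e\simeq e_+$. So $\int_{J_\tau}e\,dx$ is nonincreasing in $\tau$. A continuity argument concludes the proof.
\end{proof}

\section{Proof of Proposition \ref{p:conv}: the stress function is almost convex}

Fix $0\le\rho\in C_c^\infty((-1,1)^2)$ with $\iint\rho=1$. Put $\rho_r=r^{-2}\rho(\cdot/r)$ and $\Psi_r=\Psi*\rho_r$. Since $\int d(u)^2dx\le C$, we have $|d(u)^2*\Box\rho_r|\le Cr^{-3}$. So \eqref{coer} gives
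\begin{equation}\label{xx}
\partial_x^2\Psi_r\ge c\,e_+*\rho_r-Cr^{-3}.
\end{equation}
In case (K) this follows from $e\ge ce_+$.

\begin{lemma}\label{l:second}
There is $\eta_0>0$ such that, if $r^{-2}\le\eta\le\eta_0$ and
\[
\Psi_r(t,x+6r)+\Psi_r(t,x-6r)-2\Psi_r(t,x)\le\eta r,
\]
then for all $|t'-t|\le r$
\[
\sup_{|x'-x|\le2r}d(u(t',x'))^2+\int_{|x'-x|\le2r}e_+(t',x')\,dx'\le C\eta .
\]
\end{lemma}

\begin{proof}
The second difference equals $\int(6r-|y|)_+\,\partial_x^2\Psi_r(t,x+y)\,dy$. By \eqref{xx},
\[
\int_{|y|\le5r}(e_+*\rho_r)(t,x+y)\,dy\le C\eta .
\]
Hence $\int_{|y|\le4r}e_+(s,x+y)\,dy\le C\eta$ for some $|s-t|\le r$. Now apply Lemma \ref{l:small}.
\end{proof}

\begin{lemma}\label{l:press}
Under the hypotheses of Lemma \ref{l:second}, with $\eta=r^{-2}$ and $r$ large, we have $X^2\Psi_r(t,x)\ge-C_1r^{-3-\sigma}$ for all $|v|\le1$.
\end{lemma}

\begin{proof}
On the support of $\rho_r(z-\cdot)$ we have $d(u)\le C/r\le\epsilon_0$. There we use \eqref{vir} with $G=\frac14d^2$. Then $0\le G''\le\frac12$ and $|G'W'-W|\le Cd^{2+\sigma}$. So
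\[
X^2\Psi\ge\tfrac14(1-v^2)\,\Box d(u)^2-Cd(u)^{2+\sigma}.
\]
By Lemma \ref{l:second}, the integral of $d(u)^2$ over this support is at most $C/r$. After convolution with $\rho_r$, the two terms are therefore $O(r^{-5})$ and $O(r^{-3-\sigma})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:conv}]
Since $\Psi$ is Lipschitz, we may assume that $L$ is large. Let $r=L^{2/(6+\sigma)}$, so that $r^3=L^2r^{-3-\sigma}=L^\alpha$. At the cost of errors $O(r)$, we may replace $z$ by $z+(r,0)$ and $\Psi$ by $\Psi_r$.

Let $\ell$ be the affine function which agrees with $\tau\mapsto\Psi_r(z+\tau X)$ at $\tau=0$ and $\tau=L$. On $[0,L]\times\R$ consider
\[
\Phi(\tau,y)=\Psi_r\big(z+\tau X+(0,y)\big)-\ell(\tau)-C_1r^{-3-\sigma}\tau(L-\tau)-\frac{y^2}{72r^3}.
\]
It attains its maximum. Suppose that this happens at a point with $0<\tau<L$, and let $z^*$ be the corresponding point of spacetime. Comparing the values at $y$ and $y\pm6r$, we see that the second difference of Lemma \ref{l:second} at $z^*$ is at most $r^{-1}$. So Lemma \ref{l:press} applies at $z^*$, and gives $\partial_\tau^2\Phi\ge C_1r^{-3-\sigma}>0$. This is impossible at a maximum.

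Hence the maximum is attained at $\tau=0$ or $\tau=L$. There $\Phi\le C|y|-y^2/(72r^3)\le Cr^3$. The bound $\Phi(s,0)\le Cr^3$ gives \eqref{ac}.
\end{proof}

\section{Proof of Proposition \ref{p:prof}: the profiles do not radiate}

\emph{Step 1 (Slopes).} We divide \eqref{ac} by $s$, use it with $L/2\le s\le L$, and sum over dyadic scales. For $1\le L\le L'$ this gives
\begin{equation}\label{fw}
\frac{\Psi(z+LX)-\Psi(z)}L\le\frac{\Psi(z+L'X)-\Psi(z)}{L'}+CL^{\alpha-1}.
\end{equation}
Arguing from the other end of the segment, we get for $1\le L\le L'\le t$
\begin{equation}\label{bw}
\frac{\Psi(z)-\Psi(z-LX)}L\ge\frac{\Psi(z)-\Psi(z-L'X)}{L'}-CL^{\alpha-1}.
\end{equation}
By \eqref{fw}, the bounded quotient on its left has a limit as $L\to\infty$. The limit does not depend on $z$, since $\Psi$ is Lipschitz. This is $\psi(v)$, and
\begin{equation}\label{up}
\Psi(z+LX)-\Psi(z)\le L\psi(v)+CL^\alpha .
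\end{equation}

Let $\bar u$ be a profile of velocity $v$. Along a subsequence, $\Psi(z_n+\cdot)-\Psi(z_n)$ converges locally uniformly to a Lipschitz function $\bar\Psi$. We apply \eqref{bw} at the point $z_n+z$, with $L'$ equal to its time coordinate. Since $x_n/t_n\to v$, the quotient on the right tends to $\psi(v)$. Together with \eqref{up} this gives
\begin{equation}\label{sub}
|\bar\Psi(z+LX)-\bar\Psi(z)-L\psi(v)|\le C(1+|L|)^\alpha\qquad\text{for all }z\in\R^2,\ L\in\R .
\end{equation}

\emph{Step 2 (The case $|v|=1$).} Here $X^2\Psi=(Xu)^2$, so $X^2\bar\Psi\ge(X\bar u)^2$ by weak lower semicontinuity. Thus $\bar\Psi$ is convex along the lines of direction $X$, and by \eqref{sub} it is affine along them. Hence $X\bar u=0$, so $\Box\bar u=0$ and $W'(\bar u)=0$. The function $d(\bar u(t,\cdot))$ is continuous and tends to $0$ at infinity, and $W'\neq0$ where $0<d\le\epsilon_0$. It follows that $d(\bar u)\equiv0$.

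\emph{Step 3 (The case $|v|<1$).} By weak lower semicontinuity, \eqref{xx} holds for the pair $(\bar u,\bar\Psi)$. Hence so does Lemma \ref{l:second}. The second derivative of $\bar\Psi(0,\cdot)$ is a finite measure, so $\bar\Psi(0,y)=\beta y+o(y)$ as $y\to+\infty$, for some $\beta$. By \eqref{sub},
\[
\bar\Psi(t,x)=t\psi(v)+\beta(x-vt)+o(|z|)\qquad\text{in }\{x\ge vt\}.
\]
Fix a small $\delta>0$ and put $r=\delta|t|/20$. For $\delta|t|\le x-vt\le4|t|$, the second difference in Lemma \ref{l:second} is $o(r)$ as $|t|\to\infty$, uniformly in $x$. This range of $x$ is covered by $O(1/\delta)$ intervals of length $4r$. So the integral of $e_+[\bar u]$ over it tends to $0$. The remaining range is contained in $\{x\ge3|t|\}$. There we apply Lemma \ref{l:small} at time $0$, with $J=(2|t|,\infty)$. This proves \eqref{N}. \qed

\section{Proof of Proposition \ref{p:rig}: rigidity of tails with a sign}

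In this section we write $u$ for $\bar u$. Let $n_\pm=(\pm1,1)$ and $\partial_\pm=\partial_x\pm\partial_t$, so that $\partial_+\partial_-u=W'(u)$. We set
\[
\Gamma_z=\{z+sn_++s'n_-:s,s'\ge0\},\qquad T_\pm f(z)=\int_0^\infty f(z+sn_\pm)\,ds,\qquad K=T_+T_- .
\]
The operator $K$ preserves positivity, and $Ke^{-\lambda x}=\lambda^{-2}e^{-\lambda x}$. We use three elementary facts.
\begin{itemize}
\item[(A)] If $w$ and $\partial_+\partial_-w$ are continuous, $\partial_+\partial_-w$ is nonnegative or integrable in $\Gamma_z$, and $w\to0$ at infinity in $\Gamma_z$, then $w=K\partial_+\partial_-w$ in $\Gamma_z$. This is the limit of d'Alembert's formula on null rectangles.
\item[(B)] If $\partial_+\partial_-w=Vw$ in $\Gamma_z$, with $\sup|V|<\lambda^2$ and $w=O(e^{-\lambda x})$, then $w=0$ in $\Gamma_z$. Indeed $w=K(Vw)$, and this map is a contraction for the norm $\sup e^{\lambda x}|w|$.
\item[(C)] If two solutions have $d(u)$ bounded, and their difference has bounded support in $\Gamma_z$, then they agree in $\Gamma_z$. This is (B) with $\lambda$ large.
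\end{itemize}

\emph{Step 1 (The tail is monotone).} Let $0<\delta<1-|v|$. By \eqref{N} and Lemma \ref{l:small}, $d(u)\to0$ at infinity in $\{x\ge vt+\delta|t|\}$. So, for $R$ large, $d(u)\le\epsilon_0$ in
\[
S=\{x\ge R+vt+\delta|t|\}.
\]
In case (K), after replacing $u$ by $b-u$ and $W$ by $W(b-\cdot)$ if necessary, we have $u\le\epsilon_0$ in $S$. In case (F), after replacing $u$ by $-u$ if necessary, we have $0\le u\le\epsilon_0$ in $S$. In all three cases,
\[
W'(u)\ge0\quad\text{in }S .
\]

Note that $\Gamma_z\subset S$ for $z\in S$. We integrate the equation along the null rays from $z$. By \eqref{N}, $\partial u(\cdot+Ln_\pm)\to0$ in $L^2_{loc}$ as $L\to\infty$. Hence
\begin{equation}\label{null}
-\partial_\mp u=T_\pm W'(u)\ge0\qquad\text{a.e.\ in }S .
\end{equation}
So $u$ is nonincreasing in both directions $n_\pm$. By \eqref{N}, the limit $c_\pm=\lim_{s\to\infty}u(z+sn_\pm)\in[-\infty,0]$ does not depend on $z\in S$. By monotonicity $u\ge c_\pm$ in $S$, so $c_+=c_-=:c$. Moreover $u\to c$ at infinity in $\Gamma_z$ for each $z\in S$.

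For any $z\in\R^2$ and $L$ large, the points $z+Ln_\pm$ lie in $S$, and their two cones cover $\Gamma_z$ up to a bounded set. Suppose that $c<0$. Then $W'(u)$ has bounded support in every $\Gamma_z$, and by \eqref{null} so has $u-c$. By (C), $u\equiv c$.

From now on $c=0$. Then $u\ge0$ in $S$, and $u=KW'(u)$ by (A). These properties and the monotonicity are Lorentz invariant, and they hold for every small $\delta$. After a boost we may therefore assume that $v=0$.

\emph{Step 2 (Exponential decay).} Let $m^2=W''(0^+)$. We claim that
\begin{equation}\label{dec}
u\le C_{k,z}\,e^{-kx}\quad\text{in }\Gamma_z,\qquad\text{for all }k<m,\ z\in S .
\end{equation}
Given $k<k_1<m$ and $\delta>0$, we have $u\ge0$ and $W'(u)\ge k_1^2u$ in a sector $\{x\ge R'+\delta|t|\}$. Let $\kappa^2=k_1^2-k^2$ and $T=\pi/(2\kappa)$. Let $\varphi(t)=\cos(\kappa t)\,1_{|t|\le T}$, so that $\varphi''\ge-\kappa^2\varphi$ as measures. The bounded function
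\[
f(x)=\int\varphi(t-t_0)\,u(t,x)\,dt
\]
then satisfies $f''\ge k^2f$ for $x\ge R'+\delta(|t_0|+T)$. So $f(x)\le Ce^{-k(x-\delta|t_0|)}$. By monotonicity, $u(t_0,x+T)\le u(t,x)$ for $|t-t_0|\le T$, and therefore $u(t_0,x+T)\le Cf(x)$. In $\Gamma_z$ we have $|t|\le x+C$. Since $k<m$ and $\delta>0$ are arbitrary, \eqref{dec} follows.

\emph{Step 3 (The leading term).} Let $m'=(1+\sigma/2)m$. Fix $z\in S$ and work in $\Gamma_z$. By \eqref{dec}, $F:=W'(u)-m^2u=O(u^{1+\sigma})=O(e^{-m'x})$. Hence
\[
w=\sum_{n\ge0}m^{2n}K^{n+1}F=O(e^{-m'x}),\qquad\text{and}\qquad \ell=u-w\ \text{ satisfies }\ \ell=m^2K\ell .
\]
The same equation is solved by $E_\theta=e^{-m(x\cosh\theta-t\sinh\theta)}$, for all $\theta\in\R$. Take $\theta_0>0$ with $m\cosh\theta_0\le m'$. Since $u\ge0$, for $C$ large
\[
f=\ell+C(E_{\theta_0}+E_{-\theta_0})\ge0 .
\]
The function $f$ decays exponentially in $\Gamma_z$, and $f=m^{2n}K^nf$ for all $n$. So, for $n\ge i,j$,
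\[
(-\partial_+)^i(-\partial_-)^jf=m^{2n}T_+^{n-i}T_-^{n-j}f\ge0 .
\]
We now use Bernstein's theorem in two variables \cite[Chapter 4]{Bo}: a completely monotone function on an open quadrant is the Laplace transform of a unique positive measure on $[0,\infty)^2$. Since $\partial_+\partial_-f=m^2f$, the measure of $f$ is carried by a hyperbola. Thus
\[
\ell=\int_\R E_\theta\,d\mu(\theta),
\]
with $\mu\ge0$ away from $\pm\theta_0$. Using a second value of $\theta_0$, and uniqueness, we get $\mu\ge0$ everywhere.

Suppose that the support of $\mu$ contains some $\theta_1\ne0$. Along a ray in $\Gamma_z$ with direction $(\tanh\theta_1,1)$, the function $E_\theta$ decays in $x$ at the rate $m\cosh(\theta-\theta_1)/\cosh\theta_1$. For $\theta$ near $\theta_1$ this rate is at most some $k_0<m$. So $\ell\ge c_0e^{-k_0x}$ on the ray, with $c_0>0$. This contradicts \eqref{dec}. We conclude that
\begin{equation}\label{lead}
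u=a\,e^{-mx}+O(e^{-m'x})\quad\text{in }\Gamma_z,\qquad\text{for a constant }a .
\end{equation}

\emph{Step 4 (Conclusion).} We enlarge $R$ so that $|W''(s)|\le m_1^2<m'^2$ for $0<s\le\sup_Su$. Let $h\in\R$ and $w=u(\cdot+h,\cdot)-u$. If $z-(0,|h|)\in S$, then \eqref{lead} gives $w=O(e^{-m'x})$ in $\Gamma_z$. By (B), $w=0$ there. So $w$ vanishes on a translate of $S$, and therefore has bounded support in every cone $\Gamma_z$, $z\in\R^2$. By (C), $w\equiv0$.

Hence $u$ is a function of $x$ only, with $u''=W'(u)$. As the energy is finite, $u'^2=2W(u)$. So $u$ is a vacuum or a translate of an element of $\cS$. Undoing the boost, we obtain the claim. \qed

\section{Proof of Proposition \ref{p:rad}: the virial estimate and the radiation}\label{sec:rad}

Here $W$ is of type (P) or (K). We choose a bounded $g\in C^1(\R)$ with $|g'|\le\frac14$ and $g(0)>0$, and also $g(b)<0$ in case (K). Near the boundary of $\cV$, the function $gW'$ vanishes to first order and $W$ to second order. So, after decreasing $\epsilon_0$,
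\begin{equation}\label{g}
g(s)W'(s)\ge2W(s)\qquad\text{if }d(s)\le\epsilon_0 .
\end{equation}
Let $G'=g$, and let $I(t,x)$ be the right hand side of \eqref{vir} with $v=y:=x/t$.

\begin{lemma}\label{l:mor}
For $\phi\in C_c^\infty(-1,1)$ we have
\[
\sup_{T\ge1}\Big|\int_1^T\!\!\int\frac{\phi(x/t)}t\,I\,dx\,dt\Big|<\infty .
\]
\end{lemma}

\begin{proof}
We use the left hand side of \eqref{vir}. Its first term contributes
\[
\int\phi(y)\int_1^T\frac{d^2}{dt^2}\Psi(t,ty)\,dt\,dy,
\]
which is bounded because $\Psi$ is Lipschitz. In the second term we integrate by parts once. The weight $\vartheta=t^{-1}\phi(y)(1-y^2)$ satisfies $\|\vartheta(t)\|_{L^2}\le Ct^{-1/2}$ and $\|\partial\vartheta(t)\|_{L^2}\le Ct^{-3/2}$. Moreover $\partial G(u)=g(u)\partial u$ is bounded in $L^2$. So this term is bounded as well.
\end{proof}

\emph{Step 1 (Inside the light cone).} Let $\phi\ge0$. For a soliton $H(\gamma(x-vt))$, the right hand side of \eqref{vir} equals
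\[
(1-v^2)\big((\tfrac12+g'(H))H'^2+g(H)H''-W(H)\big)=(1-v^2)\big(g(H)H'\big)',
\]
and its integral is $0$. In $\int\phi I\,dx$ we substitute $\partial u=\sum_j\partial h_j+\mathbf r$. The cross terms tend to $0$ by Lemma \ref{l:dec}(ii). The quadratic form in $\partial u$ is uniformly positive on the support of $\phi$. The potential term converges near the centers, and far from them it is at least $(1-y^2)W(u)$, by \eqref{g}. Hence
\[
\int\phi(x/t)\,I\,dx\ge c\int\phi(x/t)\Big(\frac12|\mathbf r|^2+\omega\Big)dx-o(1).
\]
By \eqref{E}, the integral on the right has a limit. By Lemma \ref{l:mor}, this limit is $0$. Therefore
\begin{equation}\label{in}
\int_{|x|\le ct}(|\mathbf r|^2+\omega)\,dx\to0\quad\text{for all }c<1,\qquad
\psi''=M\sum_j\gamma_j\delta_{v_j}\ \text{ on }(-1,1).
\end{equation}

Fix $c_0\in(0,1)$ larger than all $|v_j|$, and let $c_1=(1+c_0)/2$. For some $T_0$ we have $d(u)\le\epsilon_0$ in the connected region $\Omega=\{t\ge T_0,\ x\ge c_0t\}$. So in $\Omega$ we have $W(u)\ge0$, and $W'(u)$ does not change sign.

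\emph{Step 2 (The incoming energy vanishes).} By Lemma \ref{l:small}, $\nabla\Psi$ is uniformly small on the line $x=t+R$, $t\ge0$, when $R$ is large. Hence $\psi(1)=0$. By \eqref{in}, $\psi$ is affine on $[c_0,1]$, so $\psi(c_0)=2\psi(c_1)$.

The function $\Psi$ is convex in the direction $(1,1)$, and
\[
-(\Psi_t+\Psi_x)(t,x)=\int_x^\infty\big(\tfrac12(u_t+u_x)^2+W(u)\big)\,dx' .
\]
Using the segment from $(t,c_0t)$ to $(2t,2c_1t)$ we obtain
\begin{equation}\label{inc}
\int_{2c_1t}^\infty\Big(\frac12(u_t+u_x)^2+W(u)\Big)(2t,x)\,dx\le\frac{\Psi(t,c_0t)-\Psi(2t,2c_1t)}t\ \to\ 0 .
\end{equation}

\emph{Step 3 (The outgoing wave scatters).} Let $\chi$ be smooth, with $\chi=0$ for $y\le c_0$ and $\chi=1$ for $y\ge c_1$. The function $q=\chi(x/t)(u_t-u_x)$ solves
\[
(\partial_t+\partial_x)q=-\chi W'(u)+Z,\qquad Z=t^{-1}(1-y)\chi'(y)(u_t-u_x).
\]
We apply Lemma \ref{l:mor} with a cutoff $\phi\ge0$ which equals $1$ on $[c_0,c_1]$ and vanishes near all $v_j$. For large $t$ we have $I\ge c|\partial u|^2$ on its support, by \eqref{g}. So $\int_{T_0}^\infty\int tZ^2\,dx\,dt<\infty$.

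On each line $x=t+\xi$, the function $Z$ is supported where $(1-c_1)t\le|\xi|\le(1-c_0)t$. On this set $\int dt/t\le C$. By the Cauchy--Schwarz inequality,
\[
\int_{T_0}^\infty|Z(t,t+\xi)|\,dt\in L^2(d\xi).
\]
Now write
\[
q(t,t+\xi)=q(T_0,T_0+\xi)+\int_{T_0}^tZ(s,s+\xi)\,ds-\int_{T_0}^t\big(\chi W'(u)\big)(s,s+\xi)\,ds .
\]
The first integral converges in $L^2(d\xi)$ by dominated convergence. The second is then bounded in $L^2(d\xi)$, and its integrand has one sign. So it converges in $L^2(d\xi)$ by monotone convergence. Thus $q(t,t+\cdot)\to F_+$ in $L^2$, for some $F_+$.

The same arguments apply for $x\le-c_0t$, and give a limit $F_-$ for $(u_t+u_x)(t,-t+\cdot)$. We define $u_L$ by
\[
(\partial_t-\partial_x)u_L=F_+(x-t),\qquad(\partial_t+\partial_x)u_L=F_-(x+t).
\]
In $\{|x|\le c_1t\}$ we have $\partial u_L\to0$ in $L^2$, and we use \eqref{in}. In $\{|x|\ge c_1t\}$ the solitons are negligible, and we use \eqref{inc} and Step 3. This proves Proposition \ref{p:rad}. \qed

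\end{document}
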